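\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\stmt}[2]{\vskip0.3cm\noindent{\bf #1}. {\sl #2}\vskip0.3cm\noindent}
\newcommand{\Z}{{\mathbb Z}}\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}\newcommand{\e}{{\bf e}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{The basis problem for Siegel modular forms of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $n,k,N\geq1$ and $\nu\geq0$ be integers, and let $V$ be a $\Q$-vector space of dimension $2k$ with a positive definite quadratic form $q$. Put $b(x,y)=q(x+y)-q(x)-q(y)$, and let $\chi$ be the Dirichlet character attached to $\Q(\sqrt{(-1)^k\det b})$. For $x\in V^n$, let $Q(x)$ be the matrix $(\frac12b(x_i,x_j))$. Let ${\cal P}_\nu$ be the space of pluriharmonic polynomials $P$ on $V_\R^n$ such that $P(xa)=\det(a)^\nu P(x)$ for $a\in GL_n(\R)$; thus ${\cal P}_0=\C$. With $\e(z)=e^{2\pi iz}$, a lattice $\Lambda\subset V^n$ and an element $P\in{\cal P}_\nu$ define the theta series
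$$\theta_{\Lambda,P}(Z)=\sum_{x\in\Lambda}P(x)\,\e(\tr Q(x)Z)$$
on the Siegel half-space of degree $n$. A lattice $L\subset V$, with dual $L^\#$, has level dividing $N$ if $q(L)\subset\Z$ and $Nq(L^\#)\subset\Z$. In that case $\theta_{L^n,P}$ is a modular form of weight $k+\nu$ and character $\chi$ for $\Gamma_0(N)\subset Sp_{2n}(\Z)$. The basis problem asks whether all cusp forms are obtained from these series. Our answer is

\stmt{Theorem 1}{Suppose that $k>\frac{3n}2+1$ and that $V$ contains a lattice of level dividing $N$. Then every cusp form of weight $k+\nu$ and character $\chi$ for $\Gamma_0(N)$ is a linear combination of the $\theta_{L^n,P}$, where $P\in{\cal P}_\nu$ and $L\subset V$ has level dividing $N$.}

For $N>1$, every real character modulo $N$ with $\chi(-1)=(-1)^k$ comes from such a space $V$, because the Hasse invariant can be chosen freely at a prime dividing $N$.

There is a companion statement for paramodular groups. Let $D={\rm diag}(t_1,\dots,t_n)$, with positive integers $1=t_1\mid t_2\mid\dots\mid t_n$. Let $\Gamma(D)$ be the stabilizer of $\Z^n\oplus D\Z^n$ in $Sp_{2n}(\Q)$. A $D$-chain is a lattice $L_1\times\dots\times L_n\subset V^n$ such that $L_1\supset\dots\supset L_n$ and each $(L_i,q/t_i)$ is even unimodular.

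\stmt{Theorem 2}{Suppose that $k>\frac{3n}2+1$ and that $V$ contains an even unimodular lattice. Then every cusp form of weight $k+\nu$ for $\Gamma(D)$ is a linear combination of the $\theta_{\Lambda,P}$, where $P\in{\cal P}_\nu$ and $\Lambda$ is a $D$-chain.}

The proof of Theorem 2 goes through a statement on modules over an arbitrary finite ring. That statement also settles the Weight Enumerator Conjecture of Nebe, Rains and Sloane ([NRS], section 5.5). The definitions are recalled below.

\stmt{Theorem 3}{For every finite representation of a finite form ring, the invariant ring of the Clifford--Weil group is spanned by the complete weight enumerators of the self-dual isotropic codes of that Type.}

In degree one, versions of the basis problem were solved by Eichler [E], Waldspurger [W1], and Hijikata, Pizer and Shemanske [HPS]. In any degree and for large weight, B\"ocherer [B] treated $N=1$, and B\"ocherer, Katsurada and Schulze-Pillot [BKS] treated squarefree $N$. Theta series of chains were introduced by B\"ocherer and Schulze-Pillot [BS], who solved the paramodular problem for squarefree level and large weight. To my knowledge both problems were open for general level. Theorem 3 is proved in [NRS] for special classes of rings, notably products of matrix rings over chain rings.

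The doubling method shows that a cusp form is a theta series attached to some adelic Schwartz function. That step (Proposition 1) assembles known results, in the manner of [GQT]. The new point is local: the Schwartz function can be replaced by characteristic functions of lattices of the right level. For this we adapt the scheme used in [W2], after [AGRS]. There, a distribution and its partial Fourier transforms are all confined to isotropic vectors. One passes to a smaller space by integrating along an isotropic subspace, and what remains is either killed by a sign in the Weil representation or is the Haar measure of a Lagrangian. We run this scheme on finite modules, with M\"obius inversion in place of homogeneity. Descent along isotropic subgroups of a finite quadratic module is a standard tool; M\"uller and Scheithauer [MS] used it to find the invariants of $SL_2(\Z)$. The M\"obius computation is the one that gives the homogeneous weight of a finite ring [GS].

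\bigskip

Fix a prime $p$, a nondegenerate quadratic space $(V_p,q)$ over $\Q_p$, and a character $\psi_p$ of $\Q_p$ with kernel $\Z_p$. Levels and $D$-chains are defined over $\Z_p$ as above. Write ${\cal S}(V_p^n)$ for the space of locally constant, compactly supported functions. Put
$$a^J=D^{-1}\,{}^ta\,D,\qquad{\cal R}=\{a\in M_n(\Z_p);\ a^J\in M_n(\Z_p)\}.$$
Let ${\cal B}$ be the set of symmetric matrices $B$ such that $BD\in M_n(\Z_p)$. Call $x\in V_p^n$ integral if $\tr BQ(x)\in\Z_p$ for all $B\in{\cal B}$. Let ${\cal F}_i$ be the unitary Fourier transform in the variable $x_i$, relative to $\psi_p(b/t_i)$. When $D=1$, put $\hat\varphi={\cal F}_1\cdots{\cal F}_n\varphi$.

\stmt{Theorem 1$'$}{Let $\varphi\in{\cal S}(V_p^n)$ be supported on integral elements and satisfy $\varphi(xa)=\varphi(x)$ for $a\in{\cal R}^\times$.

(i) Suppose that $D=1$, that $p\mid N$, and that $N\tr BQ(x)\in\Z_p$ for all $B\in{\cal B}$ and all $x$ in the support of $\hat\varphi$. Then $\varphi$ is a linear combination of functions $1_{L^n}$, with $L$ of level dividing $N$.

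(ii) Suppose that ${\cal F}_i\varphi=\varphi$ for all $i$. Then $\varphi$ is a linear combination of characteristic functions of $D$-chains.}

We first derive Theorems 1 and 2 from this. Put $G=Sp_{2n}$. Let $\omega$ be the Weil representation of $G(\A)\times O(V)(\A)$ on the Schwartz space of $V_\A^n$, for the character of $\A/\Q$ with real component $\e$. For $P\in{\cal P}_\nu$ and $\varphi\in{\cal S}(V_{\A_f}^n)$, put
$$\theta(P,\varphi)(Z)=\sum_{x\in V^n}P(x)\varphi(x)\,\e(\tr Q(x)Z).$$
We identify modular forms with their lifts to $G(\Q)\backslash G(\A)$. Then $\theta(P,\varphi)$ is the theta function of $Pe^{-2\pi\tr Q}\otimes\varphi$, and the map $\varphi\mapsto\theta(P,\varphi)$ commutes with $G(\A_f)$. Let $\Theta$ be the span of all the $\theta(P,\varphi)$.

\stmt{Proposition 1}{If $k>\frac{3n}2+1$, then $\Theta$ contains every cusp form of weight $k+\nu$ for a congruence subgroup.}

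Proof. These cusp forms make up a direct sum of irreducible unitary representations of $G(\A_f)$. It is enough to show that each irreducible subspace $\pi=\otimes\pi_p$ meets $\Theta$ nontrivially.

Let $\iota:G\times G\to Sp_{4n}$ be the doubling embedding, under which the Weil representation of $Sp_{4n}$ restricts to $\omega\otimes\bar\omega$. Let $I(s)=\otimes I_v(s)$ be the representation of $Sp_{4n}(\A)$ unitarily induced from the character $(\chi|\cdot|^s)\circ\det$ of the Siegel parabolic. Put $s_0=k-n-\frac12>0$. Since $k\geq n$, there is a nonzero $P\in{\cal P}_\nu$. Take factorizable Schwartz functions $\phi_1,\phi_2$ on $V_\A^n$, both with real component $Pe^{-2\pi\tr Q}$. Let $\Phi$ be the standard section of $I(s)$ such that $\Phi(h,s_0)=\omega(h)(\phi_1\otimes\bar\phi_2)(0)$, and let $E(h,s)$ be its Eisenstein series. For a factorizable $f\in\pi$, put
$$Z(s)(g_1)=\int_{G(\Q)\backslash G(\A)}E(\iota(g_1,g_2),s)f(g_2)\,dg_2.$$
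We use the following known results.

(a) Since $V$ is anisotropic, $E$ is holomorphic at $s_0$, and $E(\iota(g_1,g_2),s_0)$ is a constant times the integral of $\theta(g_1,y;\phi_1)\overline{\theta(g_2,y;\phi_2)}$ over $y\in O(V)(\Q)\backslash O(V)(\A)$ ([KR1]). As $y$ varies, the first factor stays in a finite-dimensional subspace of $\Theta$. Hence $Z(s)$ is holomorphic at $s_0$ and $Z(s_0)\in\Theta$.

(b) Let $\delta$ represent the open orbit of $G\times G$ on the Lagrangian Grassmannian. For ${\rm Re}(s)$ large, $Z(s)$ is the image of $f$ under the product of the operators
$$Z_v(s,\Phi_v)=\int_{G(\Q_v)}\Phi_v(\delta\iota(1,g),s)\pi_v(g)\,dg.$$
If all data are unramified outside a finite set of primes $\Sigma$, the primes outside $\Sigma$ contribute the scalar
$$c^\Sigma(s)=\frac{L^\Sigma(s+\frac12,\pi\otimes\chi)}{L^\Sigma(s+n+\frac12,\chi)\prod_{j=1}^n\zeta^\Sigma(2s+2j-1)},$$
whose numerator is the standard $L$-function ([PR]). Moreover $\Phi_v(\delta\iota(1,g),s_0)$ is a nonzero constant times $\langle\phi_{1,v},\omega(g)\phi_{2,v}\rangle$ (see [GQT], section 11).

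(c) The $Z_p(s,\Phi_p)$ are rational in $p^{-s}$, with a common denominator, and for some holomorphic section the integral is a nonzero operator independent of $s$ ([PR], [LR]). Let $r_p\geq0$ be their largest order of pole at $s_0$. The coefficient of $(s-s_0)^{-r_p}$ then defines a nonzero $G(\Q_p)\times G(\Q_p)$-map $Z_p^*:I_p(s_0)\to\pi_p\otimes\pi_p^\vee$.

(d) The quotient of $I_p(s_0)$ by the image of ${\cal S}(V_p^{2n})$ is either zero or a quotient of the Weil representation ${\cal S}(V'^{\,2n})$, for a quadratic space $V'$ over $\Q_p$ of dimension $4n+2-2k$ ([KR2]; see also [GQT], section 5).

(e) The Euler product $L^\Sigma(s,\pi\otimes\chi)$ converges absolutely and is nonzero for ${\rm Re}(s)>\frac n2+1$ ([S1]; [S2], Theorem 20.13, where $s$ is shifted by $n$).

Since $s_0+\frac12=k-n>\frac n2+1$, (e) shows that $c^\Sigma$ is holomorphic and nonzero at $s_0$.

At the real place, $f$ and $Pe^{-2\pi\tr Q}$ are lowest weight vectors of scalar weight $k+\nu>n$. They generate isomorphic holomorphic discrete series, so they have the same normalized matrix coefficient $m(g)$, which is square integrable. Thus
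$$\Phi_\infty(\delta\iota(1,g),s)=c\,\overline{m(g)}\,\alpha(g)^{s-s_0},\qquad c\neq0,$$
where $\alpha>0$ comes from the Iwasawa decomposition and is bi-invariant under $U(n)$. The function $\alpha$ is bounded: the case $P=1$ shows that $\alpha^k$ is proportional to the absolute value of a unitary matrix coefficient. So $Z_\infty$ multiplies $f$ by $c\int|m|^2\alpha^{s-s_0}dg$. This has a finite nonzero limit as $s$ decreases to $s_0$.

Let $p\in\Sigma$, and suppose that $Z_p^*$ vanishes on the image of ${\cal S}(V_p^{2n})$. By (d), $\pi_p$ is then a quotient of ${\cal S}(V'^{\,n})$, where $\dim V'=4n+2-2k<n$. A nonzero cusp form has a nonzero Fourier coefficient at some positive definite matrix $\xi$. This coefficient gives a nonzero linear form on $\pi_p$, on which the unipotent radical of the Siegel parabolic acts by $B\mapsto\psi_p(\tr B\xi)$. Its pullback is a nonzero distribution on $V'^{\,n}$ supported on $\{x;\ Q(x)=\xi\}$. But that set is empty. Therefore we can choose $\phi_{1,p}$, $\phi_{2,p}$ and $f_p$ with $Z_p^*(\Phi_p)f_p\neq0$.

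With these choices, $(s-s_0)^{\sum r_p}Z(s)$ tends to a nonzero element of $\pi$ as $s$ decreases to $s_0$. By (a), $\sum r_p=0$ and that element lies in $\Theta$. $\square$

\medskip

Let $F$ be a cusp form as in Theorem 1 or 2; in the first case take $D=1$. Let $K=\prod K_p$ be the closure of $\Gamma_0(N)$, resp. $\Gamma(D)$, in $G(\A_f)$. It acts on $F$ by a character $\lambda$, which is determined by $\chi$ in the first case and trivial in the second. Write $F=\sum_j\theta(P_j,\varphi_j)$ with factorizable $\varphi_j$, and apply the projector attached to $(K,\lambda)$. We may then assume that each local factor $\varphi$ of each $\varphi_j$ transforms under $K_p$ by $\lambda$. The group $K_p$ contains the following elements, each of which acts by a constant times the operator indicated:
\begin{itemize}
\item ${\rm diag}(a,{}^ta^{-1})$ for $a\in{\cal R}^\times$, with the operator $\varphi(x)\mapsto\varphi(xa)$;
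\item $\left(\begin{smallmatrix}1&B\\0&1\end{smallmatrix}\right)$ for $B\in{\cal B}$, with multiplication of $\varphi$ by $\psi_p(\tr BQ)$;
\item for Theorem 1 and $p\mid N$, the elements $\left(\begin{smallmatrix}1&0\\-NB&1\end{smallmatrix}\right)$, with multiplication of $\hat\varphi$ by $\psi_p(N\tr BQ)$;
\item in the remaining cases, $\left(\begin{smallmatrix}0&1/t_i\\-t_i&0\end{smallmatrix}\right)$ in the $i$-th copy of $SL_2$, with the operator ${\cal F}_i$.
\end{itemize}
Each constant equals the value of $\lambda$. For Theorem 2, they are all $1$ because $V_p$ is a sum of hyperbolic planes. For Theorem 1, take $L_0\subset V$ of level dividing $N$. The indicated operators fix the characteristic function of $L_{0,p}^n$, and the nonzero form $\theta_{L_0^n,1}$ transforms by $\lambda$.

Hence $\varphi$ is fixed by the indicated operators, and Theorem 1$'$ applies to it. At almost all $p$, the factor is already the characteristic function of the completion of one fixed lattice. So the local lattices obtained glue to global lattices of the required kind. This proves Theorems 1 and 2. $\square$

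\bigskip

It remains to prove Theorems 1$'$ and 3, and we move to finite modules. Let $R$ be a finite ring, $\epsilon\in R^\times$, and $J$ an anti-automorphism of $R$ whose square is inner. A form module is a finite left $R$-module $A$ with the following data. The first is a nondegenerate biadditive map $\beta:A\times A\to\Q/\Z$ such that
$$\beta(rx,y)=\beta(x,r^Jy),\qquad\beta(x,y)=\beta(y,\epsilon x).$$
The second is a set ${\cal Q}$ of maps $A\to\Q/\Z$, subject to three conditions:
\begin{itemize}
\item if $\eta\in{\cal Q}$ and $r\in R$, then $x\mapsto\eta(rx)$ belongs to ${\cal Q}$;
\item if $r\in R$, then $x\mapsto\beta(x,rx)$ belongs to ${\cal Q}$;
\item if $\eta\in{\cal Q}$, there is $r\in R$ with $\eta(x+y)-\eta(x)-\eta(y)=\beta(x,ry)$.
\end{itemize}
A finite representation of a finite form ring, in the sense of [NRS], is such a module.

The left and right orthogonals of a submodule $C$ coincide; denote them by $C^\perp$. An element is isotropic if every $\eta\in{\cal Q}$ vanishes on it. A submodule $C$ is isotropic if its elements are isotropic and $C\subset C^\perp$. It is Lagrangian if moreover $C=C^\perp$. By the first two conditions, $Rx$ is isotropic whenever $x$ is. By the third, $C^\perp/C$ is a form module whenever $C$ is isotropic.

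Two idempotents are equivalent, $e\sim e'$, if $e=uv$ and $e'=vu$ for some $u\in eRe'$ and $v\in e'Re$. This amounts to $Re\simeq Re'$. If $e\sim e^J$ and $u,v$ are so chosen, $(x,y)\mapsto\beta(x,vy)$ is a perfect pairing on $eA$. It defines a partial Fourier transform on the space $\C[A]$ of functions on $A$:
$$({\cal F}_{e,v}T)(x)=|eA|^{-1/2}\sum_{y\in eA}\e(\beta(x,vy))\,T(y+(1-e)x).$$
The Clifford--Weil group is generated by the ${\cal F}_{e,v}$, the action of $R^\times$, and the multiplications by $\e(\eta)$ for $\eta\in{\cal Q}$. All these operators are unitary.

Call an idempotent $e$ elementary in either of two cases: $e$ is primitive and $e\sim e^J$; or $e=e_1+e_2$, where $e_1,e_2$ are primitive, orthogonal and inequivalent, and $e_2\sim e_1^J$. In the second case also $e\sim e^J$, since $J^2$ is inner.

\stmt{Proposition 2}{Let $A_0$ be a finite abelian $p$-group with a nondegenerate quadratic form $q:A_0\to\Q/\Z$, and suppose that $p\mid N$. For $x\in A_0^n$, let $\langle x\rangle$ be the subgroup generated by its coordinates. Let $T\in\C[A_0^n]$ be invariant under $GL_n(\Z_p)$. Assume that $q(\langle x\rangle)=0$ on the support of $T$, and that $Nq(\langle x\rangle)=0$ on the support of its Fourier transform $\hat T$. Then $T$ is a linear combination of functions $1_{H^n}$, where $q(H)=0$ and $Nq(H^\perp)=0$.}

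\stmt{Proposition 3}{Let $A$ be a form module, and let $T\in\C[A]$ be invariant under $R^\times$ and supported on isotropic elements. Assume that, for each simple $R$-module $S$, $T$ is fixed by some ${\cal F}_{e,v}$ with $e$ elementary and $eS\neq0$. Then $T$ is a linear combination of characteristic functions of Lagrangians.}

These imply Theorem 1$'$. On $V_p^n$ put $\beta(x,y)=\sum_ib(x_i,y_i)/t_i$ and $\eta_B(x)=\tr BQ(x)$. For $a\in{\cal R}$ and $B\in{\cal B}$, we have
$$\beta(xa,y)=\beta(x,ya^J),\qquad\eta_B(xa)=\eta_{aB\,{}^ta}(x),\qquad\beta(x,xa)=\eta_{(a+a^J)D^{-1}}(x),$$
$$\eta_B(x+y)-\eta_B(x)-\eta_B(y)=\beta(x,yBD).$$
Here $aB\,{}^ta$ and $(a+a^J)D^{-1}$ lie in ${\cal B}$, and $BD$ lies in ${\cal R}$. Choose an ${\cal R}$-stable lattice $M\subset V_p^n$, with dual $M^\#$ for $\beta$. Take it so small that $\beta$ and the $\eta_B$ are integral on $M$, and that $\varphi$ is supported in $M^\#$ and invariant under $M$. Embed $\Q_p/\Z_p$ in $\Q/\Z$ so that $\psi_p$ becomes $\e$. Then $A=M^\#/M$ is a form module over the ring opposite to ${\cal R}/p^j{\cal R}$, for $j$ large, and $\varphi$ is a function on $A$.

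In case (i), $A$ has the form $A_0^n$ and we apply Proposition 2. In case (ii), the diagonal matrix units $E_{ii}$ are primitive idempotents fixed by $J$, with sum $1$. The transform ${\cal F}_i$ becomes ${\cal F}_{e,v}$ with $e=v=E_{ii}$, so Proposition 3 applies. The inverse image of a Lagrangian is stable under the $E_{ii}$, hence is a product $L_1\times\dots\times L_n$. Each $L_i$ is self-dual for $b/t_i$, and $q(L_i)\subset t_i\Z_p$ because $E_{ii}/t_i\in{\cal B}$. Finally $L_j\subset L_i$ for $i<j$, because $E_{ji}\in{\cal R}$. So it is a $D$-chain.

Proposition 3 also implies Theorem 3. Given a simple module $S$, take a primitive idempotent $e_1$ with $e_1S\neq0$. If $e_1\not\sim e_1^J$, the Krull--Schmidt theorem provides an idempotent $e_2\sim e_1^J$ orthogonal to $e_1$. Thus there is always an elementary $e$ with $eS\neq0$. Now the Clifford--Weil group of $A$ acts on $\C[A]^{\otimes d}=\C[A^d]$ through the generators attached to the orthogonal sum $A^d$. Every homogeneous invariant of degree $d$ is the image of an invariant tensor under $\C[A]^{\otimes d}\to{\rm Sym}^d\C[A]$. The Lagrangians $C\subset A^d$ are by definition the self-dual isotropic codes of length $d$, and the image of $1_C$ is the complete weight enumerator of $C$. Conversely, these $1_C$ are invariant by Lemma 1 below. $\square$

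\bigskip

Both propositions rest on two lemmas. For an isotropic submodule $C$, let $i_C:\C[C^\perp/C]\to\C[A]$ be pullback to $C^\perp$ followed by extension by zero. Its adjoint is summation along $C$:
$$(i_C^*T)(x+C)=\sum_{c\in C}T(x+c),\qquad x\in C^\perp.$$

\stmt{Lemma 1}{The maps $i_C$ and $i_C^*$ commute with each generator of the Clifford--Weil group.}

Proof. The generators are unitary, so it suffices to treat $i_C$. The assertion is clear for $R^\times$ and for the $\e(\eta)$. For the pairing $\beta(x,vy)$ on $eA$, the subgroups $eC$ and $eC^\perp$ are annihilators of each other, on either side. Hence ${\cal F}_{e,v}$ preserves the space of $C$-invariant functions supported in $C^\perp$. On that space it is the transform attached to $C^\perp/C$; the normalizations agree because $|eA|=|eC|^2\,|e(C^\perp/C)|$. $\square$

\medskip

For a finite module $C$, let $\mu(C)$ be the value at $(0,C)$ of the M\"obius function of its lattice of submodules. By Hall's theorem, $\mu(C)=0$ unless $C$ is a sum of simple submodules. If $C=\bigoplus S_i^{d_i}$, with pairwise nonisomorphic simple $S_i$, the lattice is a product of lattices of subspaces, and
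$$\mu(C)=\prod_i(-1)^{d_i}|{\rm End}_R(S_i)|^{d_i(d_i-1)/2}\neq0.$$
Let $\gamma(C)$ be the number of $x$ with $Rx=C$. If $C$ is cyclic, these $x$ form a single orbit under $R^\times$, by a lemma of Bass (see [Wo], section 5).

\stmt{Lemma 2}{Let $T\neq0$ be invariant under $R^\times$ and supported on isotropic elements. Suppose that $i_C^*T=0$ for every nonzero isotropic submodule $C$. Then $T(0)\neq0$, and
$$T(x)=T(0)\,\mu(Rx)/\gamma(Rx)$$
for every isotropic $x$. In particular $T$ is supported in the socle of $A$. Moreover, every semisimple isotropic submodule is cyclic.}

Proof. Let $\tau(C)$ be the sum of $T(x)$ over the $x$ with $Rx=C$. For $C$ nonzero and isotropic,
$$\sum_{C'\subset C}\tau(C')=\sum_{x\in C}T(x)=(i_C^*T)(0)=0.$$
Submodules of $C$ are isotropic, and this is the recursion that defines $\mu$. So $\tau(C)=\mu(C)T(0)$ for every isotropic $C$. Taking $C=Rx$ gives the formula, and then $T\neq0$ forces $T(0)\neq0$. If $C$ is semisimple and isotropic, then $\tau(C)\neq0$, so $C$ has a generator. $\square$

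\medskip

Proof of Proposition 2. We regard $A=A_0^n$ as a form module over $M_n(\Z/p^j\Z)$, by the formulas used above with $D=1$. Its submodules are the $H^n$, such a submodule is isotropic exactly when $q(H)=0$, and the socle is $A_0[p]^n$. We may take $N$ to be a power of $p$. Call $H$ admissible if $q(H)=0$ and $Nq(H^\perp)=0$. For such $H$, the function $1_{H^n}$ satisfies the hypotheses. After subtracting an orthogonal projection, we may assume that $T$ is orthogonal to all these functions. We show that $T=0$, by induction on $|A_0|$.

Let $H\neq0$ with $q(H)=0$. By Lemma 1, $i_{H^n}^*T$ satisfies the hypotheses for $H^\perp/H$. Admissible subgroups of $H^\perp/H$ have admissible inverse images, so $i_{H^n}^*T$ is orthogonal to the corresponding functions. By induction,
$$(1)\qquad i_{H^n}^*T=0.$$
Suppose that $T\neq0$. By Lemma 2, $T(0)\neq0$ and $T$ is supported in $A_0[p]^n$. In particular the zero subgroup is not admissible. So the least power $\ell$ of $p$ with $\ell q=0$ does not divide $N$. Put $N'=\ell/p$. This is a multiple of $N$, hence of $p$, and $N'q\neq0$.

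First case: $N'A_0\neq0$. Take $x$ in the support of $\hat T$ and put $X=\langle x\rangle$. Some nonzero $z\in N'A_0$ is orthogonal to $X$. Indeed, if $N'X=0$, all of $N'A_0$ is orthogonal to $X$. Otherwise take $z\in N'X$ and use $N'b(X,X)=0$. Let $H$ be the subgroup generated by $z$. Then $q(H)=0$, since $\ell$ divides $N'^2$. Also $H\subset pA_0$ is orthogonal to $A_0[p]$, so $T$ is supported in $(H^\perp)^n$. By (1), the sum of $T$ over every coset of $H^n$ vanishes. The character $\e(\beta(x,\cdot))$ is constant on these cosets. Hence $\hat T(x)=0$, a contradiction.

Second case: $N'A_0=0$. Then $N'q$ is additive, so $N'q=b(z,\cdot)$ for some $z\neq0$. Let $H$ be the subgroup generated by $z$. The support of $\hat T$ lies in $(H^\perp)^n$, so $T$ is invariant under translation by $H^n$. Thus $T$ takes the value $T(0)\neq0$ everywhere on $H^n$. The condition on the support of $T$ gives $q(H)=0$, and then (1) fails at the origin. $\square$

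\medskip

Proof of Proposition 3. We use induction on $|A|$; for $A=0$ the zero module is Lagrangian. Let $A\neq0$. By Lemma 1, characteristic functions of Lagrangians satisfy the hypotheses. So we may assume that $T$ is orthogonal to them, and we must show that $T=0$. Let $C\neq0$ be isotropic. Lagrangians of $C^\perp/C$ have Lagrangian inverse images, so Lemma 1 and the induction hypothesis give $i_C^*T=0$.

Suppose that $T\neq0$. By Lemma 2 we may normalize $T(0)=1$, and $T$ is then real. Applying the hypothesis to a simple submodule of $A$, we find an elementary $e$ with $eA\neq0$ and ${\cal F}_{e,v}T=T$. Evaluation at $0$ gives
$$(2)\qquad\sum_{y\in eA}T(y)=|eA|^{1/2}>1.$$

First case: $e$ is primitive. A nonzero semisimple quotient of $Re$ is simple, and $\mu=-1$ on simple modules. By Lemma 2, $T(y)\leq0$ for all nonzero $y\in eA$. This contradicts (2).

Second case: $e=e_1+e_2$. Let $S_i$ be the simple quotient of $Re_i$, so that $S_1\not\simeq S_2$. Let $C_i$ be the sum of the isotropic submodules isomorphic to $S_i$. We have $C_1=Re_1C_1$. Also $e_1^JC_1=0$, because $e_1^J\sim e_2$. Hence $\beta(C_1,C_1)=0$. The maps $\eta\in{\cal Q}$ are therefore additive on $C_1$, so $C_1$ is isotropic. The same holds for $C_2$.

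By Lemma 2, $C_i$ is cyclic. Let $k_i$ be the field ${\rm End}_R(S_i)$. Then $C_i\simeq S_i^{d_i}$ with $d_i\leq\dim_{k_i}S_i$, and $e_iS_i$ is a line over $k_i$. Thus $|e_iC_i|\leq|S_i|$, and
$$a_i=\frac{|e_iC_i|-1}{|S_i|-1}$$
lies between $0$ and $1$.

Let $y=y_1+y_2\in eA$, with $y_i=e_iy$, and suppose that $T(y)\neq0$. Then $Ry=Ry_1+Ry_2$ is isotropic and semisimple. So each $Ry_i$ is zero or isomorphic to $S_i$, and $y_i\in e_iC_i$. By Lemma 2, $T$ equals $-1/(|S_i|-1)$ on $e_iC_i\setminus\{0\}$. When $y_1$ and $y_2$ are both nonzero, $T(y)$ is either $0$ or $1/((|S_1|-1)(|S_2|-1))$. Consequently
$$\sum_{y\in eA}T(y)\leq1-a_1-a_2+a_1a_2=(1-a_1)(1-a_2)\leq1,$$
which again contradicts (2). $\square$

\medskip

Theorems 1$'$ and 3 are now proved.

\medskip

{\bf Remark.} The condition $p\mid N$ is needed in Proposition 2. Take $n=1$ and let $A_0$ be the nonsplit quadratic space of dimension $4$ over ${\mathbb F}_p$. Let $T$ equal $1$ at $0$, $-1/(p-1)$ at the other isotropic vectors, and $0$ elsewhere. Then $\hat T=-T$, although $A_0$ has no Lagrangian. This is one of the invariants found in [MS]. In Proposition 3 it is excluded by the sign in (2).

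\medskip

{\bf Remark.} The bound on $k$ and cuspidality were used only in Proposition 1. Suppose that $V$ contains a lattice of level dividing $N$. For every $k$, the argument shows that a modular form of character $\chi$ for $\Gamma_0(N)$ is a combination of the series of Theorem 1 if and only if it belongs to $\Theta$. For $k\leq\frac{3n}2+1$, membership in $\Theta$ depends on local conditions and on an $L$-value (see [GQT]), and we make no claim about it.

\bigskip

{\bf References}

\medskip

[AGRS] A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann: {\it Multiplicity one theorems}, Ann. of Math. 172 (2010)

[B] S. B\"ocherer: {\it \"Uber die Fourier-Jacobi-Entwicklung Siegelscher Eisensteinreihen}, Math. Z. 183 (1983)

[BKS] S. B\"ocherer, H. Katsurada, R. Schulze-Pillot: {\it On the basis problem for Siegel modular forms with level}, in Modular forms on Schiermonnikoog, Cambridge Univ. Press (2008)

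[BS] S. B\"ocherer, R. Schulze-Pillot: {\it Paramodular groups and theta series}, arXiv (2020)

[E] M. Eichler: {\it The basis problem for modular forms and the traces of the Hecke operators}, in Lecture Notes in Math. 320 (1973)

[GQT] W. T. Gan, Y. Qiu, S. Takeda: {\it The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014)

[GS] M. Greferath, S. E. Schmidt: {\it Finite-ring combinatorics and MacWilliams' equivalence theorem}, J. Combin. Theory Ser. A 92 (2000)

[HPS] H. Hijikata, A. Pizer, T. Shemanske: {\it The basis problem for modular forms on $\Gamma_0(N)$}, Mem. Amer. Math. Soc. 418 (1989)

[KR1] S. Kudla, S. Rallis: {\it On the Weil--Siegel formula}, J. reine angew. Math. 387 (1988)

[KR2] S. Kudla, S. Rallis: {\it Ramified degenerate principal series representations for $Sp(n)$}, Israel J. Math. 78 (1992)

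[LR] E. Lapid, S. Rallis: {\it On the local factors of representations of classical groups}, in Automorphic representations, $L$-functions and applications, de Gruyter (2005)

[MS] M. M\"uller, N. Scheithauer: {\it The invariants of the Weil representation of $SL_2(\Z)$}, arXiv (2022)

[NRS] G. Nebe, E. Rains, N. Sloane: {\it Self-dual codes and invariant theory}, Springer (2006)

[PR] I. Piatetski-Shapiro, S. Rallis: {\it $L$-functions for the classical groups}, in Lecture Notes in Math. 1254 (1987)

[S1] G. Shimura: {\it Convergence of zeta functions on symplectic and metaplectic groups}, Duke Math. J. 82 (1996)

[S2] G. Shimura: {\it Arithmeticity in the theory of automorphic forms}, Amer. Math. Soc. (2000)

[W1] J.-L. Waldspurger: {\it Engendrement par des s\'eries th\^eta de certains espaces de formes modulaires}, Invent. Math. 50 (1978)

[W2] J.-L. Waldspurger: {\it Une variante d'un r\'esultat de Aizenbud, Gourevitch, Rallis et Schiffmann}, arXiv (2009); Ast\'erisque 346 (2012)

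[Wo] J. Wood: {\it Duality for modules over finite rings and applications to coding theory}, Amer. J. Math. 121 (1999)

\end{document}
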